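\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\SN}{{\mathbb S}^{N-1}}
\newcommand{\St}{{\mathbb S}^{2}}
\newcommand{\A}{{\mathbf A}}
\newcommand{\I}{{\mathcal I}}
\newcommand{\Seg}{{\mathcal S}}
\newcommand{\Lk}{{\mathfrak L}}
\newcommand{\dist}{\mathop{\rm dist}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newenvironment{pf}{\noindent{\sc Proof}.\enspace}{\hfill\qed\medskip}
\newenvironment{pfn}[1]{\noindent{\bf Proof of {#1}.\enspace}}{\hfill\qed\medskip}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[Theorem]{Remark}

\begin{document}

\title[Aharonov-Bohm operators and minimal partitions]{Aharonov-Bohm operators with four poles and the minimal $4$-partition of the sphere}
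\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
\noindent The partition of $\SN$ into four sets which minimizes the largest first Dirichlet eigenvalue is shown to be the one generated by the regular tetrahedron, in every dimension $N\geq3$. This solves a problem left open by Helffer, Hoffmann-Ostenhof, and Terracini. We also classify the homogeneous segregated configurations in $\R^3$ of degree less than $2$: their free boundary is a plane, three half-planes at $120^\circ$, or the tetrahedral cone. The proofs combine a second variation formula with a folding argument, which shows that an Aharonov-Bohm operator on $\St$ with four half-integer poles has a triple first eigenvalue only when the poles form a regular tetrahedron.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A charged particle in a scale invariant magnetic field is described by the operator
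\[
\bigg(-i\,\nabla+\frac{\A(x/|x|)}{|x|}\bigg)^{\!2},\qquad \A(\theta)\cdot\theta=0 .
\]
Felli, Ferrero, and Terracini \cite{FFT} proved, by an Almgren type monotonicity formula, that solutions of equations driven by such operators behave at the origin like $|x|^\gamma\psi(x/|x|)$. Here $\psi$ is an eigenfunction of the angular operator $(-i\nabla_{\SN}+\A)^2$ with eigenvalue $\gamma(\gamma+N-2)$. Their theory includes the planar Aharonov-Bohm potential. It leaves out the Aharonov-Bohm potentials in $\R^3$, which are singular along lines, so that the angular operator has poles on $\St$.

When the circulations are half-integers, Aharonov-Bohm operators also govern a class of free boundary problems: spectral optimal partitions, limits of strongly competing systems, and harmonic maps into trees, see \cite{CL,CTV,GS,HHT09,NT}. The solutions consist of several nonnegative functions with disjoint supports, and the magnetic flux is carried by the lines along which an odd number of supports meet. These lines are not prescribed. To describe a singularity one must therefore find the position of the poles together with the exponent $\gamma$ and the profile $\psi$.

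The least possible exponent at a point where $k$ components meet is determined by the number
\begin{equation}\label{eq:Lk}
\Lk_k(\SN)=\inf\Big\{\max_{1\leq i\leq k}\lambda_1(\omega_i):\ \omega_1,\dots,\omega_k\subset\SN\text{ open, nonempty, pairwise disjoint}\Big\},
\end{equation}
where $\lambda_1$ is the first Dirichlet eigenvalue. A family attaining the infimum is called a \emph{minimal $k$-partition}. For $k=2$ the minimum is given by two hemispheres, see \cite{FH}. For $k=3$ and $N=3$, Helffer, Hoffmann-Ostenhof, and Terracini \cite{HHT10} proved that it is given by three equal lunes. Soave and Terracini \cite{ST} obtained the corresponding value in all dimensions, and Ognibene and Velichkov \cite{OV} described the free boundary near the resulting triple junctions. For $k=4$, the partition of $\St$ generated by the regular tetrahedron was put forward in \cite{HHT10} as the natural candidate. As far as we know, its minimality has remained open, and no minimal $k$-partition of $\St$ has been determined for any $k\geq4$.

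The same object appears in gauge theory. Taubes and Wu \cite{TW1,TW2} constructed homogeneous ${\mathbb Z}/2$ harmonic $1$-forms in $\R^3$ from Aharonov-Bohm eigenfunctions with symmetric poles, among them a tetrahedral one. Chen and He \cite{CH} proved that the tetrahedral example is rigid under small deformations.

In this paper we prove that the tetrahedral partition is the only minimal $4$-partition, in every dimension. We also show that, in $\R^3$, the singularities with exponent less than $2$ have exactly the three shapes which occur in Taylor's theorem on soap films \cite{Taylor}. The known solutions for $k=2,3$ rely on explicit eigenfunctions, which are not available for the tetrahedron. We never compute the optimal eigenvalue. We show instead that optimality forces a degenerate magnetic ground state, and that this degeneracy forces symmetry.

\subsection{Assumptions and functional setting}

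Let $X\subset\St$ be a nonempty finite set with an even number of points, the \emph{poles}. Let $\A$ be a smooth curl free tangent field on $\St\setminus X$ whose circulation around each pole is $\pi$ modulo $2\pi$. Locally $\A=\nabla\vartheta$, and the substitution $v=e^{i\vartheta}\psi$ turns $(-i\nabla_{\St}+\A)^2$ into $-\Delta_{\St}$, acting on two-valued functions which change sign around each pole. It is enough to consider real ones. They are the sections of the flat Euclidean line bundle $\I_X$ over $\St\setminus X$ with holonomy $-1$ around every point of $X$.

We denote by $H^1_X$ the space of locally $H^1$ sections of $\I_X$ such that $|v|,|\nabla v|\in L^2(\St)$. Since points have zero capacity, smooth sections with compact support in $\St\setminus X$ are dense in $H^1_X$. The form $\int_{\St}|\nabla v|^2$ on $H^1_X$ defines the \emph{Aharonov-Bohm operator} $L_X$. It has compact resolvent, and its eigenvalues, repeated according to multiplicity, are
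\[
0<\mu_1(X)\leq\mu_2(X)\leq\cdots .
\]
If $v$ is an eigenfunction with eigenvalue $\gamma(\gamma+1)$, $\gamma>0$, we call $\gamma$ its \emph{exponent}. Then $|x|^\gamma v(x/|x|)$ is a two-valued harmonic function outside the rays through the poles. Following \cite{TW2}, we say that $v$ is \emph{critical} if
\[
|v(\theta)|=O\big(\dist(\theta,X)^{3/2}\big).
\]

For a connected open set $\Omega\subset\R^N$, the class $\Seg(\Omega)$ of \emph{segregated configurations}, introduced in \cite{CTV}, consists of the maps $u=(u_1,\dots,u_k)\in H^1_{\rm loc}(\Omega,\R^k)$, $k\geq2$, such that
\begin{equation}\label{eq:S}
u_i\geq0,\qquad u_iu_j=0\ \text{ if }i\neq j,\qquad
-\Delta u_i\leq0,\qquad -\Delta\Big(u_i-\sum_{j\neq i}u_j\Big)\geq0 .
\end{equation}
Their properties are recalled in the Appendix. If $u\not\equiv0$ and $u(x_0)=0$, the Almgren frequency
\[
{\mathcal N}(x_0,r)=\frac{r\int_{B_r(x_0)}|\nabla u|^2\,dx}{\int_{\partial B_r(x_0)}|u|^2\,dS}
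\]
has a limit $\gamma(x_0)\geq 1$ as $r\to0^+$. The blow-up limits of $u$ at $x_0$ are elements of $\Seg(\R^N)$ which are homogeneous of degree $\gamma(x_0)$.

Finally, let $a_1,\dots,a_4\in\St$ be the vertices of a regular tetrahedron. For $N\geq3$ we identify $\R^3$ with $\R^3\times\{0\}\subset\R^N$ and set
\[
T_i^N=\{\theta\in\SN:\ \theta\cdot a_i>\theta\cdot a_j\text{ for all }j\neq i\},\qquad i=1,\dots,4 .
\]
The sets $T_i=T_i^3$ are equilateral spherical triangles with angles $2\pi/3$. Their vertices form the set $X_T=\{-a_1,\dots,-a_4\}$. Let $\phi_i$ be the positive $L^2$-normalized first eigenfunction of $T_i$, extended by zero. We define $\gamma_T>0$ and $U_T:\R^3\to\R$ by
\[
\gamma_T(\gamma_T+1)=\lambda_1(T_1),\qquad U_T(x)=|x|^{\gamma_T}\sum_{i=1}^4\phi_i\Big(\frac{x}{|x|}\Big).
\]
We shall see that $\frac32<\gamma_T<2$. The enclosure of $\lambda_1(T_1)$ in \cite{DS} gives $\gamma_T=1.8257\ldots$, but no numerical information is used below.

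\subsection{Statement of the main results}

Our first result solves problem (\ref{eq:Lk}) for $k=4$.

\begin{Theorem}\label{t:partition}
Let $N\geq3$ and let $\omega_1,\dots,\omega_4$ be nonempty, pairwise disjoint, open subsets of $\SN$. Then
\[
\max_{1\leq i\leq4}\lambda_1(\omega_i)\geq\gamma_T(\gamma_T+N-2).
\]
Equality holds if and only if, after an orthogonal transformation, $\omega_i\subset T_i^N$ and $T_i^N\setminus\omega_i$ has zero capacity for every $i$.
\end{Theorem}

In dimension three we obtain a complete list of the singularities with frequency less than $2$. Here the number of components is arbitrary, and no minimality of the partition is assumed.

\begin{Theorem}\label{t:cones}
Let $u\in\Seg(\R^3)$, $u\not\equiv0$, be homogeneous of degree $\gamma\in(0,2)$. Then, up to an orthogonal transformation and a positive factor, one of the following holds:
\begin{itemize}
\item[\rm (P)] $\gamma=1$ and $|u(x)|=|x_1|$;
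\item[\rm (Y)] $\gamma=\frac32$ and $|u(x)|=\big|\Re\,(x_1+ix_2)^{3/2}\big|$;
\item[\rm (T)] $\gamma=\gamma_T$ and $|u(x)|=U_T(x)$.
\end{itemize}
The nonzero components of $u$ are the restrictions of $|u|$ to the two, three, or four connected components of $\{|u|>0\}$.
\end{Theorem}

The bound $2$ cannot be raised, since the positive and negative parts of any harmonic quadratic form give a configuration of degree $2$.

\begin{Corollary}\label{c:frequency}
Let $\Omega\subset\R^3$ be a connected open set and $u\in\Seg(\Omega)$, $u\not\equiv0$. At every zero $x_0$ of $u$,
\[
\gamma(x_0)\in\{1,\tfrac32,\gamma_T\}\cup[2,+\infty).
\]
If $\gamma(x_0)=\gamma_T$, then every blow-up limit at $x_0$ is of type {\rm(T)}, and all the other zeros of $u$ near $x_0$ have frequency $1$ or $\frac32$.
\end{Corollary}

Theorem \ref{t:cones} follows from a classification of the magnetic eigenfunctions. It shows in particular that the tetrahedral example of Taubes and Wu is globally unique in its range of exponents.

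\begin{Theorem}\label{t:critical}
Let $X\subset\St$ be any nonempty finite set with an even number of points, and let $v$ be a critical eigenfunction of $L_X$ with exponent $\gamma<2$. Then, up to an orthogonal transformation and a constant factor, either
\begin{itemize}
\item[\rm (i)] $X=\{(0,0,\pm1)\}$, $\gamma=\frac32$, and $v(\theta)=\Re\,(\theta_1+i\theta_2)^{3/2}$, or
\item[\rm (ii)] $X=X_T$, $\gamma=\gamma_T$, and $|v|=U_T$ on $\St$.
\end{itemize}
\end{Theorem}

The key step is the following rigidity property of the ground state.

\begin{Theorem}\label{t:triple}
Let $X\subset\St$ consist of four points. If they are the vertices of a regular tetrahedron, then $\mu_1(X)$ has multiplicity $3$ and exponent $\gamma_T-1$. Otherwise $\mu_1(X)$ has multiplicity at most $2$.
\end{Theorem}

To prove it, we fold the sphere along the great circle through two poles. Unless the reflection exchanges the other two poles, the problem becomes one on an annulus, a disc, or two discs, where there is no room for three ground states. The nodal argument on the folded surface is modelled on the one of Helffer, M. and T. Hoffmann-Ostenhof, and Owen \cite{HHOO} for planar domains with holes. Mixed Dirichlet-Neumann problems on double covers have been used before to prove isospectrality, see \cite{JLNP}.

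The passage to higher dimensions works for any number of sets.

\begin{Theorem}\label{t:reduction}
Let $N\geq3$, $k\geq2$, and $\Lk_k(\SN)=\gamma(\gamma+N-2)$ with $\gamma>0$. Let $\omega_1,\dots,\omega_k$ be a minimal $k$-partition of $\SN$, and let $\varphi_i\geq0$ be a first eigenfunction of $\omega_i$, extended by zero. Then the functions $|x|^\gamma\varphi_i(x/|x|)$, $i=1,\dots,k$, depend only on the orthogonal projection of $x$ onto one subspace of dimension at most $k-1$.
\end{Theorem}

The use of translations to bound the effective dimension of a minimizer comes from Gaussian isoperimetric problems, see \cite{McR,MN}.

\begin{remark}
Two related questions are not addressed here. One is the minimization of the sum of the eigenvalues, as in Bishop's conjecture \cite{Bishop}. The other is whether, in Corollary \ref{c:frequency}, the orientation of the limit cone is independent of the blow-up sequence.
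\end{remark}

In section \ref{sec:low} we study the eigenfunctions of $L_X$ near the poles and count the eigenvalues below $2$. Section \ref{sec:fold} contains the folding argument. Section \ref{sec:example} describes the tetrahedral example and completes the proof of Theorem \ref{t:triple}. Theorems \ref{t:critical} and \ref{t:cones} are proved in section \ref{sec:class}, and Theorems \ref{t:reduction} and \ref{t:partition} in section \ref{sec:dim}. The results quoted from the literature are collected in the Appendix.

\medskip\noindent
{\bf Notation.}
\begin{itemize}
\item[-] $B_r(x)$ is the open ball of $\R^N$ with center $x$ and radius $r$, and $dS$ is the surface measure.
\item[-] $\#X$ is the number of points of $X$, and $\Re z$ is the real part of $z\in\C$.
\item[-] $\partial_b=b\cdot\nabla$ for $b\in\R^N$.
\item[-] A \emph{lune} of angle $\beta$ is an open region of $\St$ between two half great circles with common endpoints which meet at the angle $\beta$. A hemisphere is a lune of angle $\pi$.
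\end{itemize}

\section{Local behavior and low eigenvalues}\label{sec:low}

We begin with the form that the asymptotics of \cite{FFT} take for half-integer circulations, where they have a short and well known proof.

\begin{Lemma}\label{l:local}
Let $v$ be an eigenfunction of $L_X$, let $p\in X$, and let $z$ be a stereographic coordinate centered at $p$. There are an odd integer $m\geq1$ and $c\in\C\setminus\{0\}$ such that
\begin{equation}\label{eq:local}
v=\Re\big(c\,z^{m/2}\big)+O\big(|z|^{m/2+1}\big)\quad\text{as }z\to0,
\end{equation}
and the expansion can be differentiated. Near $p$, the nodal set of $v$ consists of $m$ arcs issuing from $p$.
\end{Lemma}

\begin{pf}
Put $z=\zeta^2$. Then $v$ becomes a single-valued odd function $h(\zeta)$ with finite Dirichlet integral. In a punctured disc it solves $\Delta h+Vh=0$, with $V$ real analytic in the whole disc. The singularity is removable, so $h$ is real analytic. The first nonzero term of its Taylor series is a harmonic polynomial of odd degree $m$, and the next one has degree at least $m+2$. This gives (\ref{eq:local}). The last statement follows from Lemma \ref{l:planar}.
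\end{pf}

We call $m=m(p)$ the \emph{index} of $v$ at $p$. Thus $v$ is critical if and only if $m(p)\geq3$ at every pole. Differentiating a critical eigenfunction produces eigenfunctions of lower energy.

\begin{Lemma}\label{l:deriv}
Let $v$ be a critical eigenfunction of $L_X$ with exponent $\gamma$, and let $U(x)=|x|^\gamma v(x/|x|)$. For $b\in\R^3$, let $w_b$ be the restriction of $\partial_bU$ to $\St$. Then $w_b\in H^1_X$ and
\[
L_Xw_b=(\gamma-1)\gamma\,w_b .
\]
At a pole $p$ of index $m$, we have $w_b=O\big(\dist(\cdot,p)^{m/2}\big)$ if and only if $b\in\R p$. In particular, if $b\neq0$ and $w_b\equiv0$, then $X\subset\R b$.
\end{Lemma}

\begin{pf}
The function $\partial_bU$ is harmonic and homogeneous of degree $\gamma-1$, so the equation holds outside $X$. Since $w_b=\gamma(b\cdot\theta)v+b\cdot\nabla_{\St}v$, the expansion (\ref{eq:local}) gives
\[
w_b=\tfrac m2\,\Re\big(c\,\beta\,z^{m/2-1}\big)+O\big(|z|^{m/2}\big),
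\]
where $\beta\in\C$ represents the component of $b$ tangent to $\St$ at $p$. We have $\beta=0$ exactly when $b\in\R p$. As $m\geq3$, the gradient of $w_b$ is $O(|z|^{-1/2})$ and hence square integrable. By density, the equation holds weakly in $H^1_X$.
\end{pf}

The next lemma is a Neumann bracketing estimate. For poles on a great circle, estimates of this type occur in the study of the index of minimal surfaces \cite{MoR}.

\begin{Lemma}\label{l:bracket}
If $\#X=2$, then $\mu_3(X)\geq2$. If $\#X=4$, then $\mu_4(X)\geq2$.
\end{Lemma}

\begin{pf}
By separation of variables, the Neumann eigenvalues of a lune of angle $\beta$ are $\nu(\nu+1)$, where $\nu=j\pi/\beta+l$ with integers $j,l\geq0$. For $\beta\leq\pi$ the second one is $2$. Suppose that $\St$ is divided into $n$ lunes of angle at most $\pi$, with all poles on their boundaries. The bundle $\I_X$ is trivial on each lune. A section with zero mean on each of them satisfies $\int|\nabla v|^2\geq2\int|v|^2$, and therefore $\mu_{n+1}(X)\geq2$.

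If $\#X=2$, we take the two hemispheres bounded by a great circle through $X$. Let $X=\{p_1,\dots,p_4\}$, and choose half great circles from $p_1$ to $-p_1$ containing $p_2$, $p_3$, $p_4$ respectively. If they divide $\St$ into three lunes of angle at most $\pi$, we are done. Otherwise two of them coincide or one of the angles exceeds $\pi$. Then $X$ lies in a closed hemisphere whose boundary contains $p_1$ and a second pole. If this hemisphere has a pole in its interior, we cut it into two lunes by a great circle through the remaining two poles. Together with the opposite hemisphere, this gives at most three lunes.
\end{pf}

\section{A folding argument}\label{sec:fold}

In this section $X=\{p_1,p_2,p_3,p_4\}$ and $C$ is a great circle through $p_1$ and $p_2$. We denote by $\sigma$ the reflection which fixes $C$, and by ${\mathbb S}^+$ one of the two open hemispheres bounded by $C$. Our aim is the following result.

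\begin{Proposition}\label{p:fold}
If $\sigma p_3\neq p_4$, then $\mu_1(X)$ has multiplicity at most $2$.
\end{Proposition}

We assume from now on that $\sigma p_3\neq p_4$. Then the set
\[
B={\mathbb S}^+\cap(X\cup\sigma X)
\]
has at most two points, and for $x\in B$ exactly one of $x$, $\sigma x$ is a pole.

Consider the pairs $(x,\iota)$, where $x\in{\mathbb S}^+\setminus B$ and $\iota$ is one of the two linear isometries from the fiber of $\I_X$ at $\sigma x$ to the fiber at $x$. They form a double cover of ${\mathbb S}^+\setminus B$. When $x$ turns once around a point of $B$, exactly one of $x$, $\sigma x$ turns around a pole, so $\iota$ changes sign. Adding one branch point over each point of $B$, we obtain a Riemann surface $\Sigma$, and
\begin{equation}\label{eq:type}
\Sigma\ \text{ is }\
\begin{cases}
\text{an open annulus}&\text{if }\#B=2,\\
\text{an open disc}&\text{if }\#B=1,\\
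\text{a union of two open discs}&\text{if }B=\emptyset .
\end{cases}
\end{equation}
We pull back the metric and the bundle $\I_X$ to $\Sigma$. A loop around a branch point projects to a loop which turns twice around a point of $B$. Hence the pulled back bundle extends to a flat line bundle on the whole of $\Sigma$.

For a section $v$ of $\I_X$ we define the \emph{folded section}
\[
Fv(x,\iota)=v(x)-\iota\, v(\sigma x).
\]
When the two sheets are added, the mixed terms cancel. Thus, for $v,v'\in H^1_X$,
\begin{equation}\label{eq:isom}
\int_\Sigma Fv\cdot Fv'=2\int_{\St}v\cdot v',\qquad
\int_\Sigma\nabla Fv\cdot\nabla Fv'=2\int_{\St}\nabla v\cdot\nabla v' .
\end{equation}

Let $w$ be an eigenfunction of $L_X$. Then $Fw$ is bounded and solves the same eigenvalue equation as $w$ outside the branch points. In a holomorphic coordinate on $\Sigma$ this equation reads $\Delta h+Vh=0$, with $V$ real analytic also at the branch points. The singularities are therefore removable, $Fw$ is real analytic on $\Sigma$, and Lemma \ref{l:planar} applies to it at every point.

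We also need to describe $\Sigma$ near its boundary. Let $x_0\in C\setminus X$, and trivialize $\I_X$ on a small disc centered at $x_0$. Above this disc, $\Sigma$ consists of two half-discs, on which $\iota=1$ and $\iota=-1$. On them
\[
Fv=v-v\circ\sigma\qquad\text{and}\qquad Fv=v+v\circ\sigma ,
\]
respectively. We call them the \emph{odd} and the \emph{even half-disc} at $x_0$. If $x$ moves past $p_1$ inside ${\mathbb S}^+$, the paths of $x$ and $\sigma x$ together form a loop around $p_1$. Hence such a motion leads from an even half-disc to an odd one. In particular:
\begin{equation}\label{eq:sheets}
\begin{minipage}{0.8\textwidth}
if $B=\emptyset$, the even half-discs at two points of $C$ which are close to $p_1$ and on opposite sides of it lie in different components of $\Sigma$.
\end{minipage}
\end{equation}

Courant's argument carries over to the folded surface.

\begin{Lemma}\label{l:courant}
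Let $w$ be an eigenfunction associated with $\mu_1(X)$, and let $\Sigma_0$ be a component of $\Sigma$ on which $Fw\not\equiv0$. Then $\{y\in\Sigma_0:Fw(y)\neq0\}$ is connected.
\end{Lemma}

\begin{pf}
Suppose not, and let $O$ be one of its components. Let $G=Fw$ in $O$ and $G=0$ in $\Sigma\setminus O$. Then $G$ is locally Lipschitz, and Lipschitz on each of the half-discs described above. Its gradient equals $\nabla Fw$ in $O$ and vanishes almost everywhere outside $O$. For $x\in{\mathbb S}^+\setminus B$ we set
\[
v(x)=\tfrac12\big(G(x,\iota)+G(x,-\iota)\big),\qquad
v(\sigma x)=\tfrac12\,\iota^{-1}\big(G(x,-\iota)-G(x,\iota)\big).
\]
These expressions do not depend on the choice of $\iota$, and $Fv=G$.

We claim that $v\in H^1_X$. The section $v$ is bounded, and it is locally Lipschitz with square integrable gradient outside $C\cup B\cup\sigma B$. Near a point of $C\setminus X$ it is Lipschitz on both sides of $C$, and
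\[
|v(x)-v(\sigma x)|=|G(x,1)|\leq|w(x)-w(\sigma x)| .
\]
The right hand side vanishes on $C$, so $v$ has no jump across $C$. Since isolated points are removable, the claim follows.

Write $Q(v,v')=\int_{\St}\big(\nabla v\cdot\nabla v'-\mu_1(X)\,v\cdot v'\big)$, and let $Q_\Sigma$ be the same form on $\Sigma$. By (\ref{eq:isom}),
\[
2Q(v,v)=Q_\Sigma(G,G)=Q_\Sigma(Fw,G)=2Q(w,v)=0 .
\]
Hence $v$ minimizes the Rayleigh quotient and is an eigenfunction. Then $G=Fv$ is real analytic on $\Sigma_0$. This is impossible, because $G$ is nonzero in $O$ and vanishes on another component of $\{Fw\neq0\}\cap\Sigma_0$.
\end{pf}

In the next lemma, a \emph{ray} is a properly embedded half-line. Each ray in a disc or in an annulus tends to one end of the surface.

\begin{Lemma}\label{l:topology}
Let $\Sigma_0$ be an open disc or an open annulus. Let $Z\subset\Sigma_0$ be a closed, locally finite graph in which at least two arcs issue from every point. If $\Sigma_0$ is a disc, assume that $Z\neq\emptyset$. If it is an annulus, assume that $Z$ contains two disjoint rays tending to the same end. Then $\Sigma_0\setminus Z$ is disconnected.
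\end{Lemma}

\begin{pf}
Adding one point for each end turns $\Sigma_0$ into a sphere. Since $Z$ is nowhere dense, it suffices to find a Jordan curve in the union of $Z$ and the added points. If $Z$ contains a cycle, we are done. Otherwise $Z$ is a locally finite forest without leaves, so every arc and every ray of $Z$ extends to a properly embedded line in $Z$. In the disc, such a line closes up to a Jordan curve.

In the annulus, extend the two given rays to lines. If one of the lines has both ends at the same added point, it closes up to a Jordan curve. If not, their closures are two arcs joining the two added points. These arcs are different, because they are disjoint in a punctured neighborhood of one endpoint. Their union then contains a Jordan curve.
\end{pf}

\begin{pfn}{Proposition \ref{p:fold}}
Suppose that $\mu_1(X)$ has multiplicity at least $3$. We choose two distinct points $x_1,x_2\in C\setminus X$ as follows. If $B\neq\emptyset$, we take them on the same arc of $C\setminus X$. If $B=\emptyset$, we take them as in (\ref{eq:sheets}). There is an eigenfunction $w\not\equiv0$ associated with $\mu_1(X)$ such that
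\[
w(x_1)=w(x_2)=0 .
\]
By (\ref{eq:isom}), $Fw\not\equiv0$ on some component $\Sigma_0$ of $\Sigma$. Let $Z$ be the zero set of $Fw$ in $\Sigma_0$. By Lemma \ref{l:planar}, it is a graph of the kind considered in Lemma \ref{l:topology}.

Suppose that the even half-disc at $x_j$ lies in $\Sigma_0$. On it, $Fw$ coincides with $h=w+w\circ\sigma$. The function $h$ is a nontrivial solution of the eigenvalue equation in a full disc around $x_j$, it is even with respect to $C$, and $h(x_j)=0$. Its normal derivative vanishes on $C$. By uniqueness for the Cauchy problem and analyticity, $x_j$ is an isolated zero of $h|_C$. By Lemma \ref{l:planar} and symmetry, a nodal arc of $h$ issues from $x_j$ into ${\mathbb S}^+$. Thus $Z$ contains a ray which converges to $x_j$ within the even half-disc.

If $\Sigma_0$ is a disc, then by our choice it contains the even half-disc at $x_1$ or at $x_2$, so $Z\neq\emptyset$. If $\Sigma_0$ is an annulus, then $Z$ contains two disjoint rays, converging to $x_1$ and $x_2$. They tend to the same end, since the even half-discs along one arc of $C\setminus X$ are all adjacent to the same boundary circle. By (\ref{eq:type}) there are no other cases. So $\Sigma_0\setminus Z$ is disconnected by Lemma \ref{l:topology}, and this contradicts Lemma \ref{l:courant}.
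\end{pfn}

\section{An example: the tetrahedral eigenfunction}\label{sec:example}

The reflection which exchanges $a_i$ and $a_j$ maps $T_i$ onto $T_j$, and $\phi_i$ to $\phi_j$. Hence $\phi_i-\phi_j$ solves the eigenvalue equation across the common edge of the two triangles. These local solutions, taken up to sign, define a section $v_T$ of a flat line bundle over $\St\setminus X_T$. Three edges meet at each vertex, so the holonomy around it is $-1$. Therefore $v_T$ is an eigenfunction of $L_{X_T}$ with exponent $\gamma_T$, and $|v_T|=U_T$ on $\St$. By Lemma \ref{l:local}, its index is $3$ at every pole, so it is critical. This is the tetrahedral example of \cite{TW1}.

\begin{Lemma}\label{l:gammaT}
We have $\frac32<\gamma_T<2$. Moreover, every open set $\omega\subset\St$ with $\lambda_1(\omega)<6$ has area greater than $4\pi/5$.
\end{Lemma}

\begin{pf}
The function $3(\theta\cdot a_1)^2-1$ is a spherical harmonic with eigenvalue $6$. It is positive in the cap $K=\{\theta\cdot a_1>1/\sqrt3\}$ and vanishes on its boundary, so $\lambda_1(K)=6$. The angle between $a_1$ and $a_j$ is $\arccos(-1/3)=2\arccos(1/\sqrt3)$ for $j\neq1$. Hence $K$ is the cap inscribed in $T_1$, and $\lambda_1(T_1)<6$. On the other hand, $T_1$ is a proper part of a lune of angle $2\pi/3$, whose first Dirichlet eigenvalue is $15/4$. This proves the bounds on $\gamma_T$. The last statement follows from Lemma \ref{l:FK}, since $K$ has area $2\pi(1-1/\sqrt3)>4\pi/5$.
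\end{pf}

\begin{pfn}{Theorem \ref{t:triple}}
Apply Lemma \ref{l:deriv} to $v_T$. The sections $w_b$ form a three-dimensional space of eigenfunctions of $L_{X_T}$, with eigenvalue $(\gamma_T-1)\gamma_T<2$. By Lemma \ref{l:bracket} there are no other eigenfunctions with eigenvalue below $2$. This proves the first statement.

Conversely, let $\mu_1(X)$ have multiplicity at least $3$. By Proposition \ref{p:fold}, for every labelling of the poles there is a reflection which fixes $p_1$ and exchanges $p_3$ and $p_4$. Hence $|p_1-p_3|=|p_1-p_4|$ for every labelling, and all six mutual distances are equal.
\end{pfn}

\section{Proofs of Theorems \ref{t:critical} and \ref{t:cones}}\label{sec:class}

\begin{pfn}{Theorem \ref{t:critical}}
We first bound the number of poles. By Lemmas \ref{l:local} and \ref{l:planar}, the nodal set of $v$, poles included, is a finite graph on $\St$. Its vertices have degree at least $2$, and the poles have degree at least $3$. Let $\kappa\geq1$ be the number of its connected components and $n$ the number of nodal domains. Euler's formula gives
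\begin{equation}\label{eq:euler}
n=1+\kappa+\sum_{\text{vertices}}\frac{\deg-2}{2}\geq2+\frac{\#X}{2}.
\end{equation}
On each nodal domain, $|v|$ is a positive Dirichlet eigenfunction with eigenvalue $\gamma(\gamma+1)<6$. By Lemma \ref{l:gammaT}, $n\leq4$. Hence $\#X$ is $2$ or $4$, and if $\#X=4$ every pole has index exactly $3$.

Let $U$ and $w_b$ be as in Lemma \ref{l:deriv}. Note that $(\gamma-1)\gamma<2$.

\smallskip\noindent{\bf Case 1: $\#X=2$.} By Lemma \ref{l:bracket}, the linear map $b\mapsto w_b$ is not injective. So $w_b\equiv0$ for some $b\neq0$, and $X\subset\R b$. After a rotation, $X=\{(0,0,\pm1)\}$ and $U$ does not depend on $x_3$. Thus $U$ is a homogeneous harmonic function of $(x_1,x_2)$ which changes sign around the origin. It follows that $U=\Re\big(c\,(x_1+ix_2)^\gamma\big)$, with $2\gamma$ an odd integer. Since $v$ is critical and $\gamma<2$, we get $\gamma=\frac32$. This is (i).

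\smallskip\noindent{\bf Case 2: $\#X=4$.} Now $b\mapsto w_b$ is injective, by Lemma \ref{l:deriv}. By Lemma \ref{l:bracket}, $L_X$ has at most three eigenvalues below $2$. Hence the sections $w_b$ form the eigenspace of $\mu_1(X)$, and this eigenvalue is triple. By Theorem \ref{t:triple}, we may assume that $X=X_T$, and $\gamma=\gamma_T$.

Let $U'(x)=|x|^{\gamma_T}v_T(x/|x|)$. Its derivatives span the same eigenspace, so there is a $3\times3$ matrix $M$ such that
\[
\partial_bU=\partial_{Mb}U'\quad\text{for all }b\in\R^3 .
\]
Both $v$ and $v_T$ have index $3$ at each pole. Taking $b=a_j$ in Lemma \ref{l:deriv}, we find $Ma_j=m_ja_j$ for some real numbers $m_1,\dots,m_4$. Up to a factor, the only linear relation among the $a_j$ is $\sum_ja_j=0$. Since $\sum_jm_ja_j=0$, all the $m_j$ are equal. Thus $\nabla U=m_1\nabla U'$, and $U=m_1U'$ by homogeneity. This is (ii).
\end{pfn}

\begin{pfn}{Theorem \ref{t:cones}}
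By Theorem \ref{t:regularity}, the set $Y=\St\cap{\rm Sing}(u)$ is finite. Each point of $\St\setminus Y$ has a neighborhood in $\St$ on which $|u|=|h|$, where $h$ is either $u_i$ or $u_i-u_j$ and solves $-\Delta_{\St}h=\gamma(\gamma+1)h$. By analyticity, these local solutions agree on overlaps up to a locally constant sign. They define a flat line bundle over $\St\setminus Y$ and a section $v$ with $|v|=|u|$ and bounded gradient.

Let $X\subset Y$ be the set of points around which the holonomy is $-1$. It has an even number of points. At the points of $Y\setminus X$ the singularity of $v$ is removable. If $X=\emptyset$, then $v$ is a spherical harmonic, so $\gamma=1$ and (P) holds. Otherwise $v$ is an eigenfunction of $L_X$. It is critical, because index $1$ in (\ref{eq:local}) is incompatible with a bounded gradient. Theorem \ref{t:critical} then gives (Y) or (T).

On each connected component of $\{|u|>0\}$ exactly one $u_i$ is nonzero. In all three cases, any two of these components share a face. They cannot carry the same $u_i$: otherwise, by (\ref{eq:S}), $u_i$ would be a nontrivial nonnegative harmonic function near a point of that face, with an interior zero. This proves the last statement.
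\end{pfn}

\begin{pfn}{Corollary \ref{c:frequency}}
By Theorem \ref{t:regularity}(iii) and Theorem \ref{t:cones}, only the last assertion needs a proof. Suppose that $\gamma(x_0)=\gamma_T$ and that there are zeros $x_n\to x_0$, $x_n\neq x_0$, with $\gamma(x_n)\geq\gamma_T$. We blow up at $x_0$ with radii $r_n=|x_n-x_0|$. Along a subsequence we obtain a limit of type (T), and $(x_n-x_0)/r_n$ converges to a zero $y\in\St$ of this limit. By monotonicity, ${\mathcal N}(x_n,\rho r_n)\geq\gamma_T$ for every $\rho>0$ and all large $n$. Hence the limit has frequency at least $\gamma_T$ at $y$. But away from the origin, a configuration of type (T) has only zeros of frequency $1$ or $\frac32$.
\end{pfn}

\section{Dimension reduction and proof of Theorem \ref{t:partition}}\label{sec:dim}

Let $\omega_i$, $\varphi_i$, and $\gamma$ be as in Theorem \ref{t:reduction}, and put $\Lambda=\gamma(\gamma+N-2)$. By Theorem \ref{t:extremal}, there are constants $c_i\geq0$, not all zero, such that the functions
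\begin{equation}\label{eq:u}
u_i(x)=c_i\,|x|^\gamma\varphi_i(x/|x|)
\end{equation}
form an element $u$ of $\Seg(\R^N)$. In fact all the $c_i$ are positive. Indeed, if $c_j=0$, then $u$ vanishes on the cone over $\omega_j$, whereas its zero set has measure zero by Theorem \ref{t:regularity}.

For $f\in H^1(\SN)$ we set
\[
q(f)=\int_{\SN}\big(|\nabla_{\SN}f|^2-\Lambda f^2\big)\,dS .
\]
Since $u_i$ is harmonic where it is positive, $q(u_i)=0$. By the definition of $\Lambda=\Lk_k(\SN)$,
\begin{equation}\label{eq:min}
\begin{minipage}{0.8\textwidth}
there are no nonnegative Lipschitz functions $f_1,\dots,f_k$ on $\SN$ with $f_if_j=0$ for $i\neq j$ and $q(f_i)<0$ for all $i$.
\end{minipage}
\end{equation}
Otherwise the open sets $\{f_i>0\}$ would form a better partition.

Our competitors are obtained by translating $u$. For $|b|<1$ let
\[
f_i^b(\theta)=u_i(\theta+b)=|\theta+b|^\gamma\,u_i\Big(\frac{\theta+b}{|\theta+b|}\Big),\qquad\theta\in\SN .
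\]
Given a smooth tangent vector field $\xi$ on $\SN$, with flow $\Psi_s$, we put
\[
q_i(b,s)=q(f_i^b\circ\Psi_s).
\]
The function $f_i^b\circ\Psi_s$ is the composition of $u_i$ with a diffeomorphism of $\SN$, multiplied by a smooth factor. After a change of variables, $q_i(b,s)$ becomes the integral of a quadratic expression in $u_i$ and $\nabla u_i$ whose coefficients depend smoothly on $(b,s)$. Hence $q_i$ is smooth near $(0,0)$. For the same reason, the integrals in the next proof depend smoothly on the center and the radius of the ball.

\begin{Lemma}\label{l:second}
For every $b\in\R^N$, as $t\to0$,
\[
\sum_{i=1}^kq(f_i^{tb})=-(2\gamma+N-3)\,t^2\int_{\SN}|\partial_bu|^2\,dS+O(t^3).
\]
\end{Lemma}

\begin{pf}
For small $t$ let $S_t=\partial B_1(tb)$, with outer normal $\nu(x)=x-tb$, and define
\[
D(t)=\int_{B_1(tb)}|\nabla u|^2,\quad H(t)=\int_{S_t}|u|^2,\quad
W(t)=\int_{S_t}|\partial_bu|^2,\quad P(t)=\int_{S_t}|\partial_\nu u|^2 .
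\]
Then $H'(t)=2\int_{S_t}u\cdot\partial_bu$. By homogeneity, $\partial_\nu u=\gamma u-t\,\partial_bu$ on $S_t$. The identities (\ref{eq:poho}) hold here for the radius $1$, by continuity in the radius. We obtain
\begin{gather}
D=\gamma H-\tfrac t2H',\qquad P=\gamma^2H-\gamma tH'+t^2W,\label{eq:DP}\\
\int_{S_t}|\nabla u|^2=2P+(N-2)D .\label{eq:P2}
\end{gather}
The function $(t,r)\mapsto\int_{B_r(tb)}|\nabla u|^2$ is homogeneous of degree $2\gamma+N-2$. Euler's identity at $r=1$ gives
\[
tD'+\int_{S_t}|\nabla u|^2=(2\gamma+N-2)D ,
\]
that is, $tD'=2\gamma D-2P$. Inserting (\ref{eq:DP}), we find $(tH')'=4tW$, and hence
\[
tH'(t)=2t^2W(0)+O(t^3).
\]
By (\ref{eq:P2}), the tangential gradient of $u$ on $S_t$ has squared $L^2$ norm $P+(N-2)D$. Therefore
\[
\sum_{i=1}^kq(f_i^{tb})=P+(N-2)D-\Lambda H=t^2W-\Big(\gamma+\frac{N-2}{2}\Big)tH' ,
\]
and the conclusion follows.
\end{pf}

The next lemma allows us to share a gain in the sum among all the components.

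\begin{Lemma}\label{l:trade}
For every $d\in\R^k$ with $\sum_id_i=0$, there is a smooth tangent vector field $\xi$ on $\SN$ such that $\partial_sq_i(0,0)=d_i$ for all $i$.
\end{Lemma}

\begin{pf}
The vector $(\partial_sq_i(0,0))_{i}$ depends linearly on $\xi$. Call two indices $i,j$ adjacent if $u_i$ and $u_j$ meet at a regular zero of $u$. Let $\xi$ be supported near such a point of $\SN$. Let $\Gamma\subset\SN$ be the interface there, and $n$ its unit normal pointing out of $\{u_i>0\}$. Hadamard's formula gives
\[
\partial_sq_i(0,0)=\int_\Gamma|\nabla u_i|^2\,\xi\cdot n,\qquad
\partial_sq_j(0,0)=-\int_\Gamma|\nabla u_j|^2\,\xi\cdot n,
\]
while the other derivatives vanish. On $\Gamma$ we have $|\nabla u_i|=|\nabla u_j|\neq0$. So the range of the linear map contains the difference of the $i$-th and $j$-th coordinate vectors.

It remains to show that the adjacency graph is connected. Suppose that the indices split into two nonempty classes with no adjacency between them. For each class, take the union of the supports of the corresponding $u_i$. These two sets divide $\R^N\setminus{\rm Sing}(u)$ into two disjoint, nonempty, relatively closed subsets. This is impossible, since a closed set of Hausdorff dimension at most $N-2$ does not disconnect $\R^N$.
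\end{pf}

\begin{pfn}{Theorem \ref{t:reduction}}
Let $E=\{b\in\R^N:\partial_bu\equiv0\}$. We have to show that $\dim E\geq N-k+1$. Consider the linear forms
\[
\ell_i(b)=\frac{d}{dt}\,q(f_i^{tb})\Big|_{t=0},\qquad i=1,\dots,k .
\]
Their sum vanishes by Lemma \ref{l:second}, so their common kernel has dimension at least $N-k+1$. It suffices to prove that this kernel is contained in $E$.

Suppose that $\ell_i(b)=0$ for all $i$ and that $\partial_bu\not\equiv0$. Then $q(f_i^{tb})=\alpha_it^2+O(t^3)$. By Lemma \ref{l:second}, the mean value $\bar\alpha=\frac1k\sum_i\alpha_i$ is negative. We choose $\xi$ by Lemma \ref{l:trade}, with $d_i=\bar\alpha-\alpha_i$. Taylor's formula gives
\[
q_i(tb,t^2)=\alpha_it^2+d_it^2+O(t^3)=\bar\alpha\,t^2+O(t^3)<0
\]
for all $i$ and small $t\neq0$. Hence the functions $f_i^{tb}\circ\Psi_{t^2}$ contradict (\ref{eq:min}).
\end{pfn}

\begin{pfn}{Theorem \ref{t:partition}}
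The function $U_T(x_1,x_2,x_3)$ is positive and harmonic in the cone over $T_i^N$. It vanishes on the boundary of this cone and is homogeneous of degree $\gamma_T$. Hence
\[
\lambda_1(T_i^N)=\gamma_T(\gamma_T+N-2).
\]
Writing $\Lk_4(\SN)=\gamma(\gamma+N-2)$ with $\gamma>0$, we get $\gamma\leq\gamma_T<2$.

By Theorem \ref{t:extremal}, minimal $4$-partitions exist. Let $\omega_1,\dots,\omega_4$ be any of them, and let $u$ be given by (\ref{eq:u}). By Theorem \ref{t:reduction}, after a rotation $u$ depends only on $(x_1,x_2,x_3)$. As a function of these variables, it is an element of $\Seg(\R^3)$ which is homogeneous of degree $\gamma<2$ and has four nonzero components. By Theorem \ref{t:cones}, it is of type (T). Thus $\gamma=\gamma_T$, which proves the inequality.

Moreover, after an orthogonal transformation, $\varphi_i$ is a multiple of the first eigenfunction of $T_i^N$ for every $i$. This function is continuous, positive in $T_i^N$, and belongs to $H^1_0(\omega_i)$. So $T_i^N\setminus\omega_i$ has zero capacity. For $j\neq i$, the open set $\omega_i$ does not meet $\omega_j$, which has full measure in $T_j^N$. Hence $\omega_i$ does not meet the closure of $T_j^N$, and $\omega_i\subset T_i^N$. Conversely, removing a relatively closed set of zero capacity from $T_i^N$ does not change its first eigenvalue.
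\end{pfn}

\appendix
\section*{Appendix}
\setcounter{section}{1}
\setcounter{Theorem}{0}

We state here the known results used above. The first is the local description of planar nodal sets, see \cite{HW}.

\begin{Lemma}\label{l:planar}
Let $h\not\equiv0$ be a real solution of $\Delta h+Vh=0$ in a planar domain, with $V$ real analytic. Near a zero of order $j\geq1$, the zero set of $h$ consists of $2j$ arcs which issue from that point and form equal angles.
\end{Lemma}

The second is the Faber-Krahn inequality on the sphere, see \cite{FH,Sperner}.

\begin{Lemma}\label{l:FK}
If $\omega\subset\St$ is open and $K$ is a spherical cap with the same area, then $\lambda_1(\omega)\geq\lambda_1(K)$.
\end{Lemma}

The regularity theory of segregated configurations is due to Conti, Terracini, and Verzini \cite{CTV}, Caffarelli and Lin \cite{CL}, and Tavares and Terracini \cite{TT}; see also \cite{GS}. For the last sentence of (ii), which is the two-dimensional theory applied on $\St$, see \cite{HHT10,TT}.

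\begin{Theorem}\label{t:regularity}
Let $\Omega\subset\R^N$ be a connected open set and $u\in\Seg(\Omega)$, $u\not\equiv0$.
\begin{itemize}
\item[\rm (i)] The map $u$ is locally Lipschitz, and $u_i$ is harmonic in $\{u_i>0\}$. For every $x_0\in\Omega$ and almost every $r$ such that $B_r=B_r(x_0)\Subset\Omega$,
\begin{equation}\label{eq:poho}
\begin{gathered}
\int_{B_r}|\nabla u|^2=\int_{\partial B_r}u\cdot\partial_\nu u,\\
r\int_{\partial B_r}|\nabla u|^2=(N-2)\int_{B_r}|\nabla u|^2+2r\int_{\partial B_r}|\partial_\nu u|^2 .
\end{gathered}
\end{equation}
\item[\rm (ii)] Call a zero of $u$ regular if, in a neighborhood of it, exactly two components $u_i,u_j$ are nonzero and $u_i-u_j$ is harmonic with nonvanishing gradient. The other zeros form a relatively closed set ${\rm Sing}(u)$ of Hausdorff dimension at most $N-2$. If $\Omega=\R^3$ and $u$ is homogeneous, then $\St\cap{\rm Sing}(u)$ is finite.
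\item[\rm (iii)] Let $u(x_0)=0$. Then ${\mathcal N}(x_0,r)$ is nondecreasing in $r$, and $\gamma(x_0)\geq1$. Every sequence $r_n\to0^+$ has a subsequence along which the maps $u(x_0+r_n\,\cdot)$, normalized in $L^2(\SN)$, converge locally uniformly and in $H^1_{\rm loc}$. The limit is a nonzero element of $\Seg(\R^N)$, homogeneous of degree $\gamma(x_0)$.
\end{itemize}
\end{Theorem}

The extremality conditions for minimal partitions are due to Helffer, Hoffmann-Ostenhof, and Terracini \cite[Theorem 3.4]{HHT09}; for the sphere see also \cite{HHT10,ST,TT}.

\begin{Theorem}\label{t:extremal}
The infimum $\Lambda=\Lk_k(\SN)$ in (\ref{eq:Lk}) is attained. Let $\omega_1,\dots,\omega_k$ be any minimal $k$-partition, and let $\varphi_i\in H^1_0(\omega_i)$ be nonnegative first eigenfunctions. There are $c_i\geq0$, not all zero, such that the functions $f_i=c_i\varphi_i$ satisfy
\[
-\Delta_{\SN}f_i\leq\Lambda f_i,\qquad
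-\Delta_{\SN}\Big(f_i-\sum_{j\neq i}f_j\Big)\geq\Lambda\Big(f_i-\sum_{j\neq i}f_j\Big)
\]
in the sense of distributions on $\SN$. Equivalently, if $\Lambda=\gamma(\gamma+N-2)$ with $\gamma>0$, their homogeneous extensions of degree $\gamma$ form an element of $\Seg(\R^N)$.
\end{Theorem}

\end{document}
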